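\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Bochner--Riesz means on closed contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $1\le p\le\infty$, the critical order of $L^p$ Bochner--Riesz summability for the class of all sub-Laplacians on a closed contact manifold of dimension $d$. With $\gamma=|\frac1p-\frac12|$ it equals
$\max\{\frac{d-1}2\gamma,\ \frac{2d}3\gamma-\frac16,\ d\gamma-\frac12\}$.
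In particular, for $p\ne2$ the Euclidean index is valid for every sub-Riemannian metric if and only if $\gamma\ge1/d$. The positive result comes from a $p$-sensitive spectral multiplier theorem, which holds for all fat distributions and requires no symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\ge3$ with a contact distribution $H\subset TM$. A smooth metric on $H$ and a smooth positive density on $M$ determine the \emph{sub-Laplacian}
\[
L=\nabla_H^*\nabla_H=\sum_jX_j^*X_j ,
\]
where $(X_j)$ is a local orthonormal frame of $H$. The operator $L$ has discrete spectrum. We ask for which $\nu\ge0$ the Bochner--Riesz means
\[
S^\nu_R=(1-R^{-2}L)_+^\nu,\qquad R>0,
\]
are uniformly bounded on $L^p(M)$. Throughout, $\gamma=|\frac1p-\frac12|$.

For the Laplace--Beltrami operator, Sogge \cite{So} showed that the Euclidean condition $\nu>d\gamma-\frac12$ is sufficient, for every metric, in the Stein--Tomas range $\gamma\ge\frac1{d+1}$. General multipliers are treated in \cite{SS}. The proof follows Fefferman and Stein \cite{Fe}: one combines an $L^p\to L^2$ bound for spectral clusters with H\"older's inequality on metric balls.

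For sub-Laplacians, balls of radius $\varrho$ have volume $\varrho^{Q}$ with $Q=d+1$, and the general theory \cite{DOS} gives summability for $\nu>Q\gamma$. On the standard spheres the multiplier theorems of Cowling--Sikora \cite{CS} and Cowling--Klima--Sikora \cite{CKS} are sharp for $p=1$, and interpolation leads to $\nu>(d-1)\gamma$; see also \cite{ACMM}. Casarino and Peloso \cite{CP} studied Riesz means on these spheres through restriction estimates and obtained $\nu>d\gamma$. These arguments use the symmetry of the sphere. The lack of methods for general structures is emphasized in \cite{MMNG,MM}. We know of no closed contact manifold for which the critical index has been published for some $p\notin\{1,2,\infty\}$.

The obstruction is the failure of the Stein--Tomas theorem, found by M\"uller \cite{Mu} on the Heisenberg group. On that group it was recently overcome by M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}, who reached the Euclidean index for $p\le\frac{2(d+1)}{d+4}$. They split the wave propagator according to the number $k$ of turns made by the geodesics. The $k$th piece lives on a set much smaller than a metric ball, and this compensates for the growth in $k$ of its Stein--Tomas constant. Their proof rests on the explicit Schr\"odinger kernel of the group.

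We use this idea to solve the problem on closed contact manifolds, apart from the endpoint. Put
\begin{equation}\label{eq:index}
\nu(p)=\begin{cases}
\frac{d-1}2\gamma,&0\le\gamma\le\frac1{d+3},\\[2pt]
\frac{2d}3\gamma-\frac16,&\frac1{d+3}\le\gamma\le\frac1d,\\[2pt]
d\gamma-\frac12,&\frac1d\le\gamma\le\frac12 .
\end{cases}
\end{equation}
This is the largest of the three expressions.

\begin{theorem}\label{thm:BR}
Let $(M,H)$ be a closed contact manifold and $1\le p\le\infty$.
\begin{enumerate}
\item[(i)] For every metric and density, the $S_R^\nu$ are uniformly bounded on $L^p(M)$ if $\nu>\nu(p)$.
\item[(ii)] For every metric and density, uniform boundedness implies $\nu\ge d\gamma-\frac12$.
\item[(iii)] There are a metric on $H$ and a density, independent of $p$, for which uniform boundedness implies $\nu\ge\nu(p)$.
\end{enumerate}
\end{theorem}

Thus every contact sub-Laplacian has the Euclidean critical index for $p\le\frac{2d}{d+2}$ and in the dual range, and this is false for every other $p\neq2$. The analogue of (ii) on the Heisenberg group is due to Martini (see \cite[\S1]{MNSS}), and related lower bounds are in \cite{MMNG}. The three expressions in \eqref{eq:index} also occur in the eigenfunction bounds near a turning point of a potential \cite{KT,KTZ}.

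Part (i) holds for more general multipliers and distributions. Let $H$ have rank $d_1$ and corank $d_2\ge1$, so that $d=d_1+d_2$, and put $Q=d_1+2d_2$. One calls $H$ \emph{fat} if the form $\zeta([X,Y])$ is nondegenerate on $H$ for each nonzero covector $\zeta$ annihilating $H$. Contact distributions are the case $d_2=1$. Define
\begin{equation}\label{eq:beta}
\begin{aligned}
\beta&=\max\Big\{\tfrac{d-1}2\gamma,\ \big(d-\tfrac{d_1+1}3\big)\gamma-\tfrac16,\ d\gamma-\tfrac12\Big\},\\
\nu(p)&=\max\Big\{\beta,\ \tfrac{Q-2}2\gamma\Big\}.
\end{aligned}
\end{equation}
This agrees with \eqref{eq:index} if $d_2=1$. In all cases $\nu(p)=d\gamma-\frac12$ for $\gamma\ge\frac1{d_1+1}$.

\begin{theorem}\label{thm:mult}
Let $L$ be a sub-Laplacian for a fat distribution on a closed manifold. Let $1\le p\le\infty$ and $\alpha>\nu(p)+\frac12$. Then, for all $F$ in the Sobolev space $L^2_\alpha(\R)$ which are supported in $[\frac12,2]$,
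\[
\sup_{\Lambda>0}\|F(\sqrt L/\Lambda)\|_{p\to p}\le C\|F\|_{L^2_\alpha}.
\]
\end{theorem}

Theorem \ref{thm:BR}(i) follows. Indeed, on $[0,\infty)$ the function $(1-s^2)^\nu_+$ is the sum of an even test function and a function supported in $[\frac12,1]$ which lies in $L^2_\alpha$ for all $\alpha<\nu+\frac12$.

\subsubsection*{On the methods used in the proofs}
At spectral frequency $\la$, the geodesics making about $k$ turns in unit time correspond to Euclidean frequencies of size $\la k$. From \cite{MNSS} we take the decomposition in $k$, the localization of each piece to a small set, and the rescaling to boxes of dimensions $k^{-1}\times k^{-2}$, followed by a $TT^*$ argument with one horizontal variable frozen. Dyadic decompositions in the central frequency also underlie the results of Niedorf \cite{Ni} on M\'etivier groups.

On a manifold there is no explicit kernel, and times $T\gg1$ cannot be scaled away. We work instead with the guiding centre coordinates of charged particle motion; compare the normal forms in \cite{CHT}. Commutators with these coordinates show that the $k$th piece travels a Euclidean distance of at most about $T/k$. A positive commutator argument in the spirit of Mourre \cite{Mo} shows that, for $T\le k$, it spends only a fraction $(kT)^{-1}$ of its time in any one box. These two gains exactly suffice for $T\sim k$.

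The middle exponent in \eqref{eq:index} has a geometric source. The curvature which is missing in the vertical directions reappears at third order in time. The examples in (iii) use the instability of a closed geodesic over logarithmic times, a familiar device in the construction of quasimodes \cite{CdVP}. For the middle exponent we combine it with a focal point.

\subsubsection*{A guide through the paper}
Section \ref{sec:cons} states two key estimates and derives Theorem \ref{thm:mult} from them. The confinement estimate is proved in Section \ref{sec:conf}, and the cluster estimate in Sections \ref{sec:box} and \ref{sec:unit}. Section \ref{sec:nec} contains the necessary conditions. The curvature computation is in Appendix \ref{app}.

\subsection*{Further directions and open problems}
We do not treat the endpoint $\nu=\nu(p)$. For $\gamma<1/d$, particular metrics such as that of the standard sphere may have a smaller index than \eqref{eq:index}. For $d_2>1$ we prove that \eqref{eq:beta} is sharp only when $\gamma\ge\frac1{d_1+1}$.

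\section{Consequences of the cluster and confinement estimates}\label{sec:cons}

Until the end of Section \ref{sec:unit}, $H$ is fat. By duality we work on $L^q$ with $q\ge2$, so that $\gamma=\frac12-\frac1q$.

\subsection{Standard facts and charts}
We shall use the following classical results.
\begin{enumerate}
\item[(F1)] Carnot--Carath\'eodory balls of small radius $\varrho$ have measure $\sim\varrho^Q$, and they are comparable to the boxes of scale $\varrho$ defined below \cite{NSW}.
\item[(F2)] The operator $\cos(t\sqrt L)$ has propagation speed at most one \cite{Me}, and the heat kernel has Gaussian bounds \cite{JS}. Hence, for even Schwartz functions $\Phi$, the norm $\|\Phi(\sqrt L/\Lambda)\|_{q\to q}$ is bounded by a Schwartz seminorm of $\Phi$, uniformly in $\Lambda$ \cite{DOS}.
\item[(F3)] For a product $X^I$ of $|I|$ horizontal vector fields, $\|X^If\|_2\lesssim\|(1+L)^{|I|/2}f\|_2$ \cite{RS}.
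\end{enumerate}

Write $z=(x,u)\in\R^{d_1}\times\R^{d_2}$ and $B_\sigma=\{|x|\le\sigma,\ |u|\le\sigma^2\}$. Given a point of $M$, take coordinates from a fixed finite atlas. Change them affinely so that the point becomes $0$ and $H_0=\{u=0\}$. Then $B_\varrho$ is called the \emph{box of scale $\varrho$} at that point.

A \emph{chart of scale $\varrho$} is obtained by pulling back under $(x,u)\mapsto(\varrho x,\varrho^2u)$. In it we write $X_j$ and $L$ for $\varrho X_j$ and $\varrho^2L$, and we divide the measure by $\varrho^Q$. For $\varrho\le\varrho_0$ the chart contains $B_{100}$. Put
\[
\xi_j(z,\zeta)=\zeta(X_j(z)),\qquad \omega_{ij}=\{\xi_i,\xi_j\}=\zeta([X_i,X_j]).
\]
As $\varrho\to0$, the $X_j$ converge smoothly to the frame of the nilpotent approximation, which is again fat. By compactness the following properties hold uniformly in the chart. The $X_j$ are bounded in $C^\infty$, their projections to $\R^{d_1}$ form a matrix with bounded inverse, and
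\begin{equation}\label{eq:fat}
\|\omega(z,\zeta)^{-1}\|\lesssim|\zeta|^{-1}\qquad\text{if }|\xi(z,\zeta)|\le c_0|\zeta| .
\end{equation}
The construction can be repeated at any point inside a chart, with a translation and a shear $u\mapsto u+Sx$ as the affine change.

After conjugation by the square root of the density we may use Lebesgue measure in the chart. Then $L$ is the sum of the squares of the symmetrized operators $-iX_j$, plus a smooth function.

\subsection{The key estimates}
Fix a chart, a number $\la\ge1$ and a small $\eps>0$. We write $A\lessapprox B$ for $A\le C_\eps\la^{C\eps}B$. A term is \emph{negligible} if it is $O(\la^{-N})$ for all $N$, relative to the $L^2$ norm of the data.

Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. For $k=1,2,4,\dots$ let
\[
\Delta_kf=\psi_k\big(\tfrac{D}{\la k}\big)(\chi f),\qquad\sum_k\Delta_kf=\chi f,
\]
be a Euclidean Littlewood--Paley decomposition. Here $\psi_1$ is supported in $|\zeta|\le2$, and for $k\ge2$ the function $\psi_k$ is independent of $k$ and supported in $\frac12\le|\zeta|\le2$. The constants in the next two propositions do not depend on the chart.

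\begin{proposition}\label{prop:cluster}
Let $1\le T\le k\le\la^{1+\eps}$, and let $I\subset[\la/4,4\la]$ be an interval of length at most $1/T$. Then
\[
\|\Delta_k\one_I(\sqrt L)f\|_{L^q(B_1)}\lessapprox(\la/k)^{\beta}\,k^{Q\gamma}\,(kT)^{-\gamma}\|f\|_2 .
\]
\end{proposition}

\begin{proposition}\label{prop:conf}
There are $c_1,C_1>0$ with the following property. Let $T\ge1$, $k\le\la^{1+\eps}$ and $r:=\la^{3\eps}T/k\le c_1$. Let $z_0\in B_1$ and $\Phi\in C^\infty_c((0,\infty))$. If $f\in L^2(M)$ vanishes on the Euclidean ball $|z-z_0|\le C_1r$, then
\[
\sup_{|t|\le4T}\ \sup_{|z-z_0|\le r}\big|\Delta_ke^{itL/\la}\Phi(\sqrt L/\la)f(z)\big|
\]
is negligible.
\end{proposition}

We first show how these imply the multiplier theorem.

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Bounded values of $\Lambda$ involve only finitely many eigenfunctions, so let $\Lambda\ge1/\varrho_0$. Extend $F$ evenly and take its Littlewood--Paley decomposition $F=\sum_RF_R$, $R=1,2,4,\dots$. Thus $\supp\widehat{F_R}\subset[-R,R]$ and $\|F_R\|_2\lesssim R^{-\alpha}\|F\|_{L^2_\alpha}$. Fix $R$ and put
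\[
\varrho=\min(R/\Lambda,\varrho_0),\qquad\la=\varrho\Lambda,\qquad T=R/\la .
\]
Then $1\le\la\le R$, and either $T=1$ or $\varrho=\varrho_0$.

Cover $M$ by the sets $B_1$ of charts of scale $\varrho$. In such a chart our operator is $F_R(\sqrt L/\la)$. Its values on $B_1$ depend only on the restriction of $f$ to a set of normalized measure $O(1)$, and these sets have bounded overlap. For $T=1$ this follows from (F1) and (F2), and for $\varrho=\varrho_0$ we take all of $M$.

Let $G=\phi F_R$, where $\phi$ is an even cutoff supported in $\frac14<|s|<4$ and equal to $1$ near $\supp F$. The Schwartz seminorms of $F_R-G$ are $O(R^{-N}\|F\|_2)$. Since $\eps$ is arbitrary, it suffices by (F2) to prove
\begin{equation}\label{eq:goal}
\|G(\sqrt L/\la)f\|_{L^q(B_1)}\lessapprox R^{\nu(p)+\frac12}\|F_R\|_2\|f\|_q
\end{equation}
for $f$ supported in a set of measure $O(1)$.

The $X_j$ and their brackets span the tangent space. By (F3), each Euclidean derivative of $G(\sqrt L/\la)f$ therefore costs at most $\la^2$. So the pieces $\Delta_k$ with $k>\la^{1+\eps}$ may be discarded, and $O(\log 2\la)$ values of $k$ remain. Fix one of them and let $T'=\min(T,k)$.

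Split $[\la/4,4\la]$ into intervals $I$ of length $\sim1/T$, and at most $1/T$. The Plancherel--P\'olya inequality gives $\sum_I\sup_{s\in I}|G(s/\la)|^2\lesssim R\|F_R\|_2^2$. By Proposition \ref{prop:cluster} with $T'$ in place of $T$, and Cauchy--Schwarz,
\begin{equation}\label{eq:2q}
\|\Delta_kG(\sqrt L/\la)\|_{L^2\to L^q(B_1)}\lessapprox(\la/k)^{\nu(p)}k^{Q\gamma}(kT')^{-\gamma}R^{\frac12}\|F_R\|_2 .
\end{equation}

We claim that passing from $\|f\|_2$ to $\|f\|_q$ gains a factor $\lessapprox(T'/k)^{d\gamma}$. If $r=\la^{3\eps}T/k>c_1$, this is H\"older's inequality on $\supp f$. Otherwise $R\le\la^3$. Choose $\Phi=1$ on $[\frac14,4]$ and use Fourier inversion to write
\[
G(\sqrt L/\la)=\int g(t)\,e^{itL/\la}\,\Phi(\sqrt L/\la)\,dt .
\]
Here $\|g\|_1\lesssim R^C\|F_R\|_2$. For $|\tau|\le R$, $|t|\ge4T$ and $\sigma\ge\frac1{16}$, the phase $\tau\sqrt\sigma-\la t\sigma$ has derivative of size $\la|t|$. Hence $\int_{|t|\ge4T}|g|\lesssim R^{-N}\|F_R\|_2$. By Proposition \ref{prop:conf}, on each Euclidean ball of radius $r$ we may thus replace $f$ by its restriction to the concentric ball of radius $C_1r$. Apply \eqref{eq:2q} and H\"older's inequality there, and sum over the balls in $\ell^q$. This gains $r^{d\gamma}$ and proves the claim.

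The contribution of $\Delta_k$ to \eqref{eq:goal} is therefore $\lessapprox R^{1/2}\|F_R\|_2\|f\|_q$ times
\[
\la^{\nu(p)}k^{(d_2-1)\gamma-\nu(p)}(T')^{(d-1)\gamma}
\le\la^{\nu(p)}(T')^{(Q-2)\gamma-\nu(p)}\le(\la T)^{\nu(p)} .
\]
Here we used $k\ge T'$ and $\nu(p)\ge\frac{Q-2}2\gamma\ge(d_2-1)\gamma$. Since $\la T=R$, this proves \eqref{eq:goal}.
\end{proof}

\section{Guiding centres and the confinement estimate}\label{sec:conf}

\subsection{Preliminaries on the calculus}
Let $\hbar=(\la k)^{-1}$, and let $\Op$ be the Weyl quantization with parameter $\hbar$. With $Z_j=k\Op(\xi_j)$ we have
\begin{equation}\label{eq:L}
\la^{-2}L=\sum_jZ_j^2+\la^{-2}c(z),
\end{equation}
where $c$ is smooth. Call $f$ \emph{tame} if $\|Z^If\|_{L^2(B_{10})}\lesssim_I1$ for all $I$. By (F3), a function with $\|f\|_2\lesssim1$ and with $\sqrt L$-spectrum in $[0,C\la]$ is tame.

For $\la^{2\eps}/k\le r\le1$, let $S_r$ be the class of symbols with support in a fixed compact set and with $|\partial^\alpha_{z,\zeta}a|\lesssim_\alpha r^{-|\alpha|}$. Since $k\le\la^{1+\eps}$,
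\begin{equation}\label{eq:small}
\hbar r^{-2}+(kr)^{-1}+(\la r)^{-1}\lesssim\la^{-\eps}.
\end{equation}
Hence the usual calculus \cite[Ch.~4]{Zw} applies, with negligible remainders. At negligible cost we cut off all operators in $z$, so that they also act on $M$.

\begin{lemma}\label{lem:char}
If $f$ is tame and $a\in S_r$ vanishes where $|\xi|\le r$, then $\Op(a)f$ is negligible.
\end{lemma}

\begin{proof}
Write $a=r^{-1}\sum a_j\xi_j$ with $a_j=ra\xi_j/|\xi|^2\in S_r$. Up to a negligible operator,
\[
\Op(a)=(kr)^{-1}\sum_j\Op(a_j)Z_j+\hbar r^{-2}\Op(a_0),
\]
where $a_0\in S_r$ is supported in $\supp a$. As $Z_jf$ is tame, we may iterate and use \eqref{eq:small}.
\end{proof}

\subsection{Guiding centres}
Let $K=B_8\times\{\frac1{16}\le|\zeta|\le16\}$. Fix a cutoff $\vartheta$ which equals $1$ near $K\cap\{\xi=0\}$ and is supported in a small neighborhood of this set. By \eqref{eq:fat}, $\omega$ is invertible on $\supp\vartheta$. For a smooth function $\phi$ on phase space define
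\begin{equation}\label{eq:sharp}
\phi^\sharp=\phi+\sum_jb_j\xi_j,\qquad b_j=-\vartheta\sum_l(\omega^{-1})_{jl}\{\xi_l,\phi\}.
\end{equation}
Then $\{\xi_i,\phi^\sharp\}=(1-\vartheta)\{\xi_i,\phi\}+\sum_j\{\xi_i,b_j\}\xi_j$. Consequently, on $K$,
\begin{equation}\label{eq:m}
\{\xi_i,\phi^\sharp\}=\sum_jm_{ij}\xi_j,
\end{equation}
where the $m_{ij}$ are smooth and equal $\{\xi_i,b_j\}$ near $\{\xi=0\}$.

Applying \eqref{eq:sharp} to the coordinate functions gives the guiding centre map $\Theta=(z^\sharp,\zeta^\sharp)$. It satisfies
\begin{equation}\label{eq:Theta}
|\Theta(z,\zeta)-(z,\zeta)|\lesssim\vartheta\,|\xi| ,
\end{equation}
and the right side is uniformly small by the choice of $\vartheta$. A symbol is called \emph{adapted} if it has the form $a=a_0\circ\Theta$, where $a_0\in S_r$ is supported in $B_4\times\{\frac18\le|\zeta|\le8\}$. Such a symbol belongs to $S_r$ and is supported in $K$.

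\begin{lemma}\label{lem:comm}
If $a\in S_r$ is adapted, there are $a_I\in S_r$ supported in $\supp a$ such that, up to a negligible operator,
\[
[\la^{-2}L,\Op(a)]=\frac\hbar r\sum_{|I|\le2}\Op(a_I)Z^I .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:m} and the chain rule, $\{\xi_i,a\}=r^{-1}\sum_ja_{ij}\xi_j$ with $a_{ij}\in S_r$. The symbol of $[Z_i,\Op(a)]$ is $-ik\hbar\{\xi_i,a\}$ modulo $k\hbar^3r^{-3}S_r$. Moreover $k\Op(a_{ij}\xi_j)=\Op(a_{ij})Z_j$ modulo $(\la r)^{-1}\Op(S_r)$. Hence
\[
[Z_i,\Op(a)]=\frac\hbar{ir}\Big(\sum_j\Op(a_{ij})Z_j+\Op(a_{i0})\Big),\qquad a_{i0}\in S_r .
\]
Insert this in \eqref{eq:L} and move the remaining factor $Z_i$ to the right, using $[Z_i,\Op(S_r)]\subset(\la r)^{-1}\Op(S_r)$. The commutator with $c$ lies in $\hbar r^{-1}\Op(S_r)$. All terms in these expansions are supported in $\supp a$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:conf}}
Let $C_0$ be large. For $j\ge1$ let $A_j=\Op(a_j)$, where
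\[
a_j=\chi_j\big((z^\sharp-z_0)/r\big)\,\widetilde\chi_j(\zeta^\sharp).
\]
The $\chi_j$ equal $1$ on the ball of radius $C_0$ and are supported in the ball of radius $2C_0$. The $\widetilde\chi_j$ equal $1$ on $\frac14\le|\zeta|\le4$ and are supported in $\frac18\le|\zeta|\le8$. Each cutoff equals $1$ near the support of its predecessor. If $c_1$ is small, the $a_j$ are adapted.

Let $\|f\|_2=1$ and $f_l(t)=(\la^{-2}L)^le^{itL/\la}\Phi(\sqrt L/\la)f$. These functions are tame.

We first check that $A_jf_l(0)$ is negligible. By Lemma \ref{lem:char} we may cut $a_j$ to the set $|\xi|\le2r$. There \eqref{eq:Theta} gives $|z-z_0|\le C_1r/4$, if $C_1$ is large. On the other hand, $f_l(0)$ is negligible on $|z-z_0|\le C_1r/2$. This follows from finite propagation speed, because the Carnot--Carath\'eodory distance of this ball from $\supp f$ is $\gtrsim r\ge\la^{\eps-1}$.

Now put
\[
N_{j,l}=\sup_{|t|\le4T}\sum_{|I|\le2}\|Z^IA_jf_l(t)\|_2 .
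\]
We omit negligible terms in the rest of the proof. Since $A_{j+1}$ may be inserted on the right in Lemma \ref{lem:comm},
\[
\|[\la^{-2}L,A_j]f_l(t)\|_2\lesssim\hbar r^{-1}N_{j+1,l}.
\]
Duhamel's formula and $\la T\hbar/r=\la^{-3\eps}$ then give $\|A_jf_l(t)\|_2\lesssim\la^{-3\eps}N_{j+1,l}$ for $|t|\le4T$. By (F3),
\[
N_{j,l}\lesssim\sup_t\big(\|\la^{-2}LA_jf_l(t)\|_2+\|A_jf_l(t)\|_2\big)\lesssim\la^{-3\eps}(N_{j+1,l}+N_{j+1,l+1}).
\]
Each $N_{j,l}$ is bounded, so by iteration $N_{1,0}$ is negligible.

Finally, by \eqref{eq:Theta}, $a_1=1$ where $|z-z_0|\le3r$, $\frac13\le|\zeta|\le3$ and $|\xi|\le r$. Lemma \ref{lem:char} shows that $\Delta_k(1-A_1)f_0(t)$ is negligible on $|z-z_0|\le2r$. Bernstein's inequality converts these $L^2$ bounds into the asserted pointwise bound. \qed

\section{Non-concentration in small boxes}\label{sec:box}

In this section and the next, $T,k,I$ are as in Proposition \ref{prop:cluster}, and $f=\one_I(\sqrt L)f$ with $\|f\|_2=1$. Choose $E\sim1$ with $\la\sqrt E\in I$. Then $f$ and $\la T(\la^{-2}L-E)f$ are tame.

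\begin{proposition}\label{prop:box}
If $B$ is a box of scale $4\la^\eps/k$ at a point $z_0\in B_1$, then
\[
\|\Delta_kf\|^2_{L^2(B)}\lessapprox(kT)^{-1}.
\]
\end{proposition}

Since $T\le k$, this is trivial unless $\la$ is large and $k\ge\la^{10\eps}$, which we now assume. Put $r=\la^{-\eps}$.

\subsection{Microlocalization}
Take a partition of unity at scale $r$ on a $Cr$-neighborhood of the set $\{z=z_0,\ \xi=0,\ \frac14\le|\zeta|\le4\}$, and compose it with $\Theta$. This gives $\lessapprox1$ adapted symbols $a$. By Lemma \ref{lem:char} and \eqref{eq:Theta}, $\Delta_kf=\sum_a\Delta_k\Op(a)f$ on $B$, up to a negligible error. The kernel of $\Delta_k$ is negligible beyond distance $\la^\eps\hbar\le\la^{2\eps}k^{-2}$. So it suffices to estimate one function $v=\Op(a)f$ in $L^2(B')$, where $B'$ is the box of scale $\la^{2\eps}/k$ at $z_0$.

By Lemma \ref{lem:char}, $v$ is microlocalized in a ball of radius $O(r)$ about a point $(z_0,\zeta_0)$ at which $\xi=0$. We may therefore cut off the $\xi_j$ outside a large compact set, and regard the $Z_j$ as bounded self-adjoint operators of norm $O(k)$. Write $Z$ for the column $(Z_j)$. By \eqref{eq:L}, Lemma \ref{lem:comm} and $T\le k\le\la^{1+\eps}$,
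\begin{equation}\label{eq:quasi}
e:=(Z^*Z-E)v\qquad\text{satisfies}\qquad\|e\|_2\lessapprox(\la T)^{-1}.
\end{equation}

\subsection{The conjugate operator}
Choose a real function $\phi(z)$, bounded in $C_c^\infty$, with
\[
\phi(z_0)=0,\qquad d\phi(z_0)=\zeta_0,\qquad(X_iX_l+X_lX_i)\phi(z_0)=0 .
\]
At $(z_0,\zeta_0)$ we then have $X_l\phi=0$ and $X_iX_l\phi=\frac12\omega_{il}$. So the coefficients in \eqref{eq:m} satisfy
\begin{equation}\label{eq:half}
m_{ij}(z_0,\zeta_0)=-\tfrac12\sum_l(\omega^{-1})_{jl}\,\omega_{il}=\tfrac12\delta_{ij}.
\end{equation}
Put
\[
\cA=\la^{-3\eps}k^2\Op(\phi^\sharp),\qquad\kappa=\la^{-3\eps}k^2\hbar\le\la^{-2\eps},\qquad R_\tau=(\cA+i\tau)^{-1}\quad(|\tau|\ge1).
\]
The operator $\cA$ is self-adjoint, with $\|\cA\|\lesssim\la^2$. Its commutator with an element of $\Op(S_r)$ has norm $O(\kappa/r)=O(\la^{-\eps})$. Commuting $R_\tau$ with a sequence of nested cutoffs shows that it preserves microlocalization in an $O(r)$-ball about $(z_0,\zeta_0)$, with errors $O(\la^{-N}|\tau|^{-1})$. These errors are harmless in the integrals below, and we omit them.

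If $w$ is microlocalized in such a ball, then \eqref{eq:m} and \eqref{eq:half} give
\[
\big\|[Z,\cA]w+\tfrac{i\kappa}2Zw\big\|\lesssim\kappa r\,(\|Zw\|+\|w\|).
\]
Since $[Z,R_\tau]=-R_\tau[Z,\cA]R_\tau$, it follows that
\begin{equation}\label{eq:res}
ZR_\tau w=R_\tau\Big(Zw+\tfrac{i\kappa}2ZR_\tau w+O\big(\kappa r(\|ZR_\tau w\|+\|R_\tau w\|)\big)\Big).
\end{equation}
Let $N_\tau=\|R_\tau Zv\|+\|R_\tau v\|$, which is even in $\tau$. As $\kappa$ is small, \eqref{eq:res} first gives $\|ZR_\tau v-R_\tau Zv\|\lesssim\kappa N_\tau$, and then
\begin{equation}\label{eq:res2}
[Z,R_\tau]v=\tfrac{i\kappa}2R_\tau^2Zv+R_\tau e_\tau,\qquad\|e_\tau\|\lesssim\kappa rN_\tau .
\end{equation}
Next apply \eqref{eq:res} with $-\tau$ and $w=R_\tau v$. We get $ZR_\tau^*R_\tau v=R_\tau^*e'_\tau$ with $\|e'_\tau\|\lesssim N_\tau$. Pairing \eqref{eq:quasi} with $R_\tau^*R_\tau v$ now yields
\[
E\|R_\tau v\|^2\lesssim\|R_\tau Zv\|N_\tau+\|R_\tau e\|\|R_\tau v\| ,
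\]
and therefore
\begin{equation}\label{eq:N}
N_\tau\lesssim\|R_\tau Zv\|+|\tau|^{-1}\|e\| .
\end{equation}

\subsection{The positive commutator}
Define
\[
\Omega(s)=\int_1^\infty\frac{s\log\tau}{s^2+\tau^2}\,d\tau,
\qquad\text{so that}\qquad
\Omega'(s)=\int_1^\infty\frac{d\tau}{s^2+\tau^2}
\]
by an integration by parts. On the spectrum of $\cA$ we have
\[
|\Omega(s)|\lesssim\log\la,\qquad\int_1^\infty\frac{\log\tau}{s^2+\tau^2}\,d\tau\lesssim(\log\la)\,\Omega'(s).
\]
Put $\mathcal N^2=\int_1^\infty N_\tau^2\,d\tau$. Then $\int_1^\infty N_\tau^2\log\tau\,d\tau\lesssim\mathcal N^2\log\la$.

We have $\Omega(\cA)=\frac12\int_1^\infty(R_\tau+R_{-\tau})\log\tau\,d\tau$. Thus \eqref{eq:res2} gives
\begin{align*}
\operatorname{Im}\langle\Omega(\cA)v,e\rangle
&=\operatorname{Im}\langle[Z,\Omega(\cA)]v,Zv\rangle\\
&=-\frac\kappa2\langle\Omega'(\cA)Zv,Zv\rangle+O(\kappa r\mathcal N^2\log\la).
\end{align*}
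The last inner product equals $\int_1^\infty\|R_\tau Zv\|^2d\tau$. By \eqref{eq:N}, and since $r\log\la$ is small, we conclude that
\begin{equation}\label{eq:Nbound}
N_1^2\lesssim\mathcal N^2\lesssim\kappa^{-1}\|e\|\log\la+\|e\|^2\lessapprox(kT)^{-1}.
\end{equation}

It remains to pass from $\cA$ to the box. By \eqref{eq:sharp},
\[
\Op(\phi^\sharp)=\phi-k^{-1}\sum_{j,l}(X_l\phi)\Op\big(\vartheta(\omega^{-1})_{jl}\big)Z_j+O(\hbar).
\]
Since $d\phi(z_0)$ annihilates $H_{z_0}$, on $B'$ we have $|\phi|\lessapprox k^{-2}$ and $|X_l\phi|\lessapprox k^{-1}$. Writing $v=(\cA+i)R_1v$, we obtain
\[
\|v\|_{L^2(B')}\lessapprox\|R_1v\|+\|ZR_1v\|\lesssim N_1 .
\]
Together with \eqref{eq:Nbound}, this proves Proposition \ref{prop:box}. \qed

\section{Reduction to unit scale and the cluster estimate}\label{sec:unit}

After a box of scale $1/k$ has been dilated to unit size, the semiclassical parameter is $h=k/\la$. Let $H^N_h$ denote the Sobolev norm defined with the derivatives $h\partial$.

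\begin{lemma}\label{lem:local}
In a chart, let $(h^2L-E)v=hv_1$ on $B_2$, where $E\sim1$ and $\la^{-1}\le h\le\la^\eps$. Assume that $v\in L^2(\R^d)$ has Fourier support in $\{|hD_u|\le2\}$. Then, for a fixed $N$ and up to a negligible term,
\[
\|v\|_{L^q(B_1)}\lessapprox h^{-\beta}\big(\|v\|_{L^2(B_{4\la^\eps})}+\|v_1\|_{H^N_h(B_2)}\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
Let $v=\Delta_kf$ and $v_1=h^{-1}(\la^{-2}L-E)v$. The operators $\la[Z_j,\Delta_k]$ are $\hbar$-pseudodifferential with symbols bounded in $C_c^\infty$, and $\la(\la^{-2}L-E)f$ is tame. Hence
\begin{equation}\label{eq:v1}
\|Z^I(\hbar\partial)^\alpha v_1\|_2\lesssim(h\la)^{-1}=k^{-1}\le(kT)^{-1/2}.
\end{equation}
By (F1) we can cover $B_1$ by boxes $B$ of scale $1/k$ whose dilates by $4\la^\eps$ have overlap $\lessapprox1$. Dilate each $B$ to unit size. The shear does not change $u$-frequencies, and the dilation divides them by $k^2$. So Lemma \ref{lem:local} applies, and on scaling back it gives
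\[
\|v\|_{L^q(B)}\lessapprox h^{-\beta}k^{Q\gamma}n_B .
\]
Here $n_B$ is the sum of the $L^2$ norms, on the enlarged box, of $v$ and of finitely many $Z^I(\hbar\partial_u)^\alpha v_1$.

We have $\sum_Bn_B^2\lessapprox1$. Proposition \ref{prop:box} and \eqref{eq:v1} give $\sup_Bn_B^2\lessapprox(kT)^{-1}$. Thus $\|(n_B)\|_{\ell^q}\lessapprox(kT)^{-\gamma}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Normalize the expression in parentheses to be $1$. By the support hypothesis, all $(h\partial_u)^\alpha v$ are bounded in $L^2(B_2)$. The operator $L$ is elliptic in $x$ modulo terms containing $\partial_u$. So the equation bounds $v$ in $H^m_h(B_{3/2})$, where $m$ is as large as we wish if $N$ is large. For $h\gtrsim1$ Sobolev's inequality finishes the proof, so let $h$ be small.

Multiply $v$ by a cutoff. The part with $|hD_u|\ge3$ is $O(h)$ in a high norm $H_h^{m'}$, by the support hypothesis. The same holds for the part with $|hD_u|\le4$ which lies away from $\{|\xi|^2=E\}$, because $h^2L-E$ is elliptic there. By Sobolev's inequality these parts are $O(h^{1-d\gamma})$ in $L^q$. After a finite partition of unity, we may assume that $v$ is microlocalized near one point of $\{|\xi|^2=E\}$, with $\|v\|_2\lesssim1$ and $\|(h^2L-E)v\|_2\lesssim h$.

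Rotate $x$ and write $z=(t,y,u)$, with dual variables $(\tau,\eta,\mu)$, so that $\partial_\tau|\xi|^2\sim1$ at this point. Put $\theta=(\eta,\mu)$. Then $|\xi|^2-E$ is a nonvanishing multiple of $\tau+b(z,\theta)$, with $b$ real. As in \cite{KTZ}, it follows that $(hD_t+b^w)v=O_{L^2}(h)$.

Let $U(t,s)$ be the unitary propagator of $hD_t+b^w$, multiplied on both sides by microlocal cutoffs. By Duhamel's formula and the $TT^*$ argument, it suffices to prove
\begin{equation}\label{eq:TT}
\Big\|\int U(t,s)g(s)\,ds\Big\|_q\lessapprox h^{-2\beta}\|g\|_{q'}
\end{equation}
on a short time interval. Modulo $O(h^\infty)$, the kernel of $U(t,s)$ is
\[
h^{1-d}\int e^{\frac ih(\psi(z,\theta)-(y_0,u_0)\cdot\theta)}a(s,z,\theta)\,d\theta ,
\]
where $|\nabla_H\psi|^2=E$, $\psi|_{t=s}=(y,u)\cdot\theta$, and $a$ is a symbol with small support. With $\ell=t-s$, we claim that
\begin{equation}\label{eq:disp}
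\|U(t,s)\|_{1\to\infty}\lesssim h^{1-d}\Big(1+\frac{|\ell|}h\Big)^{-\frac{d_1-1}2}\Big(1+\frac{|\ell|^3}h\Big)^{-\frac{d_2}2}.
\end{equation}

Let $|\ell|\ge h$. The phase equals $(u-u_0)\cdot\mu+\ell(w\cdot\eta+\psi_1)$, where $w=(y-y_0)/\ell$ and $\psi_1$ is smooth in $(\ell,s,y,u,\theta)$. By Lemma \ref{lem:hess}, $\psi_1$ has a nondegenerate Hessian in $\eta$. If there is no critical point in $\eta$ near the support of $a$, we gain arbitrary powers of $h/|\ell|$, which implies \eqref{eq:disp}.

Otherwise stationary phase in $\eta$ gives the factor $(h/|\ell|)^{(d_1-1)/2}$, a new symbol, and a phase $(u-u_0)\cdot\mu+\Psi$. The function $\Psi$ is smooth in $(\ell,s,y,u,w,\mu)$, and $\partial^2_\mu\Psi$ is the Schur complement of $\partial_\eta^2\psi$ in $\partial_\theta^2\psi$. By Lemma \ref{lem:hess} this matrix is comparable to $-\ell^3$ times the identity. By Taylor's formula in $\ell$ it is therefore $\ell^3$ times a smooth, uniformly definite matrix. Thus the phase is an affine function of $\mu$ plus $\ell^3$ times a uniformly smooth and uniformly concave one. Stationary phase in $\mu$ completes the proof of \eqref{eq:disp}.

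Interpolate \eqref{eq:disp} with the $L^2$ bound and use Young's inequality. The part of \eqref{eq:TT} with $|t-s|\sim\ell\in[h,1]$ then has norm at most a constant times
\[
\ell^{1-2\gamma}\Big[h^{1-d}(h/\ell)^{\frac{d_1-1}2}\min(1,h/\ell^3)^{\frac{d_2}2}\Big]^{2\gamma}.
\]
The part $|t-s|\le h$ obeys the bound for $\ell=h$. This expression is a power of $\ell$ on each side of $h^{1/3}$, so it is largest at one of $\ell=1$, $h^{1/3}$, $h$. These values give the three terms in the definition \eqref{eq:beta} of $\beta$, in that order. Summing over dyadic $\ell$ proves \eqref{eq:TT}.
\end{proof}

\section{Necessary conditions}\label{sec:nec}

Suppose that the $S_R^\nu$ are uniformly bounded on $L^q$, where by duality $q\ge2$. Let $h\to0$ with $1/h\in2\pi\Z$, and put $P=h^{-1}(h^2L-1)$. In this section $\lessapprox$ allows powers of $\log(1/h)$. By Duhamel's formula and (F3), errors which are $O(h^\infty)$ in $C^\infty$ remain so under $e^{-isP}$ for $|s|\lesssim\log(1/h)$.

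\subsection{Two preliminary lemmas}

\begin{lemma}\label{lem:sub}
There is an $N$ such that, for $0\le T\lesssim\log(1/h)$ and $w\in C^\infty(M)$,
\[
\|w\|_q\lessapprox h^{-\nu}\sum_{j\le2N}\|e^{-iTP}P^jw\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $\Phi(b)=e^{iTb}(1+b^2)^{-N}$ with $N$ large. Its Weyl fractional derivative satisfies $|D^{\nu+1}\Phi(b)|\lesssim(1+T)^C(1+|b|)^{-\nu-2}$, and
\[
\Phi(P)=c_\nu\int(b-P)_+^\nu\,D^{\nu+1}\Phi(b)\,db .
\]
The operator $(b-P)_+^\nu$ is $(b+h^{-1})_+^\nu$ times a Bochner--Riesz mean. Hence $\|\Phi(P)\|_{q\to q}\lessapprox h^{-\nu}$. Apply this to $e^{-iTP}(1+P^2)^Nw$.
\end{proof}

Next, let $|\nabla_H\varphi|=1$ near a fixed compact set, where $\varphi$ may be defined modulo $1$. Let $V=\nabla_H\varphi$, and let $\mathcal F_s$ be the flow of $2V$.

\begin{lemma}\label{lem:wkb}
Let $h^{1/2-\eps}\le\rho\le1$, $|\partial^\alpha a|\lesssim\rho^{-|\alpha|}$, and $2\le T\lesssim\log(1/h)$. Assume that for $z\in\supp a$ and $0\le\sigma\le s\le T$:
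\begin{enumerate}
\item[(a)] $\mathcal F_s(z)$ stays in the compact set;
\item[(b)] each derivative of $\mathcal F_{-\sigma}$ at $\mathcal F_s(z)$ is bounded by a power of $T$;
\item[(c)] $\int_0^s\Div V(\mathcal F_\sigma z)\,d\sigma=ms+O(\log T)$, for a constant $m$.
\end{enumerate}
Then $\|e^{-iTP}(e^{i\varphi/h}a)\|_\infty\lessapprox e^{-mT}$.
\end{lemma}

\begin{proof}
The function $e^{i\varphi/h}a(s)$ solves $i\partial_sw=Pw$ exactly when
\begin{equation}\label{eq:transport}
(\partial_s+2V+\Div V)a(s)=-ihLa(s).
\end{equation}
Solve this formally by $\sum h^ja_j(s)$, integrating along the flow. The $a_j(s)$ are supported in $\mathcal F_s(\supp a)$. By (b), (c) and induction,
\[
|\partial^\alpha a_j(s)|\lessapprox\rho^{-2j-|\alpha|}e^{-ms}.
\]
Since $h\rho^{-2}\le h^{2\eps}$, a long enough partial sum approximates the solution to any prescribed order in $h$.
\end{proof}

\subsection{Focusing solutions and the proof of (ii)}\label{sec:focus}
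This subsection applies to any fat structure. Take coordinates $z=(t,y,u)$ centered at a point $z_*$, with $H_{z_*}=\{u=0\}$. For small $\theta=(\eta,\mu)$ solve
\[
|\nabla_H\psi|=1,\qquad\psi|_{t=0}=(y,u)\cdot\theta ,
\]
choosing the solution along whose rays $t$ increases. Fix a small $s_0>0$, and then a much smaller $\delta>0$. Let $\chi_0\ge0$ denote bump functions supported in the unit ball and equal to $1$ near $0$.

For $0\le s\le s_0$ let $a(s,z,\theta)$ be the classical symbol solving \eqref{eq:transport} for the phase $\psi(\cdot,\theta)$, modulo $O(h^\infty)$, with $a(0,z,\theta)=\chi_0(z/\delta)$. For $h^{1/3}\le\rho\le\delta$ put
\begin{equation}\label{eq:w}
w(s,z)=\int e^{i\psi(z,\theta)/h}a(s,z,\theta)\,\chi_0(\eta/\rho)\chi_0(\mu/\delta)\,d\theta .
\end{equation}
Then $e^{-isP}P^jw(0)=(i\partial_s)^jw(s)+O(h^\infty)$, and the right side is again of the form \eqref{eq:w}.

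Since $\partial_\theta\psi$ is constant along rays, it vanishes exactly on the ray from $z_*$ with parameter $\theta$. For small $t>0$ the Hessian $\partial^2_\theta\psi$ is definite, by Lemma \ref{lem:hess}. Near the ray $\theta=0$ there is thus a unique smooth critical point $\theta_c(z)=(\eta_c,\mu_c)$. The critical value $\varphi_0$ satisfies $|\nabla_H\varphi_0|=1$, and the integral curves of $\nabla_H\varphi_0$ are the rays from $z_*$. As $\rho\ge h^{1/3}$, stationary phase gives
\begin{equation}\label{eq:out}
e^{-is_0P}P^jw(0)=h^{\frac{d-1}2}e^{i\varphi_0/h}a^{(j)}+O(h^\infty),\qquad|\partial^\alpha a^{(j)}|\lesssim\rho^{-|\alpha|}.
\end{equation}
The $a^{(j)}$ are supported where $|\eta_c|\le\rho$, within $O(\delta)$ of a point on the ray $\theta=0$.

For $\rho=\delta$ we have $|w(0,z)|\gtrsim1$ when $|z|\le ch$. Lemma \ref{lem:sub} with $T=s_0$ gives $h^{d/q}\lessapprox h^{-\nu+(d-1)/2}$. Hence $\nu\ge d\gamma-\frac12$, which proves Theorem \ref{thm:BR}(ii).

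\subsection{The model}
From now on $H$ is contact. Consider $(\R/\Z)\times\R^{d-1}$, with coordinates $(t,y_1,y',u)$, $y'\in\R^{d-3}$, and contact form
\[
du-y_1\,dt-\tfrac12\langle Jy',dy'\rangle ,
\]
where $J$ is the standard symplectic matrix. A horizontal frame is
\[
Y_0=\partial_t+y_1\partial_u,\qquad Y_1=\partial_{y_1},\qquad Y'_j=\partial_{y'_j}+\tfrac12(Jy')_j\partial_u .
\]

The contact dilations $(t,\sigma^2y_1,\sigma y',\sigma^2u)$ shrink any compact set into any neighborhood of the circle $\{y=0,u=0\}$. Every Darboux chart of $M$ contains an embedded isotropic circle, and symplectic vector bundles over a circle are trivial. By the neighborhood theorem for isotropic submanifolds \cite[\S2.5]{Ge}, the two circles have contactomorphic neighborhoods.

So $M$ contains two disjoint copies of any compact part of the model. We prescribe a metric on each copy, use Lebesgue measure on both, and extend these data arbitrarily to $M$.

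Given a function $b$, declare the horizontal fields
\begin{equation}\label{eq:V}
V=Y_0+b\,\partial_{y_1}+y'\cdot\partial_{y'},\qquad Y_1,\qquad Y'_j
\end{equation}
to be orthonormal. Then $\nabla_Ht=V$, so $\varphi=t$ solves the eikonal equation.

\subsection{The bound $\nu\ge\frac{d-1}2\gamma$}
On the first copy take $b=2y_1-2u$. The flow of $V$ is linear in $(y,u)$, with eigenvalues $1\pm i$ and $1$, and $\Div V=d-1$. Let
\[
\rho=h^{1/2-\eps},\qquad w=e^{it/h}\chi_0\big((y,u)/\rho\big),\qquad e^{2T}=c/\rho .
\]
By linearity of the flow and $h\rho^{-2}\le1$, each $P^jw$ is $e^{it/h}$ times an amplitude as in Lemma \ref{lem:wkb}. That lemma applies with $m=d-1$. Lemma \ref{lem:sub} now gives
\[
\rho^{(d-1)/q}\lessapprox h^{-\nu}\rho^{(d-1)/2}.
\]
Letting $\eps\to0$ we obtain $\nu\ge\frac{d-1}2\gamma$.

\subsection{The bound $\nu\ge\frac{2d}3\gamma-\frac16$}
On the second copy we arrange that the rays leaving a point in one horizontal direction remain trapped, while the neighboring rays separate from them exponentially.

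\subsubsection{The trapping region}
Let $\varkappa\ge0$ be a nonzero smooth function on $\R/\Z$ which vanishes on $[-\frac14,\frac14]$. Put
\[
\Gamma=-\varkappa(t)u^2,\qquad n=(y_1-\Gamma,\,y'),\qquad b=Y_0\Gamma+y_1-\Gamma .
\]
The field \eqref{eq:V}, which we now call $V_1$, satisfies
\begin{equation}\label{eq:ode}
V_1n=n,\qquad V_1u=-\varkappa u^2+n_1,\qquad\Div V_1=d-2-2\varkappa u .
\end{equation}
Let $\rho=h^{1/3}$, and define $T$ by $\rho e^{2T}=(\log\frac1h)^{-3}$.

Consider an orbit of $2V_1$ starting with $|n|\lesssim\rho$ and with $u$ close to $1$. Then $\int_0^T|n|\,ds\lesssim T^{-3}$. The solution $\bar u$ of $\bar u'=-2\varkappa\bar u^2$ with the same initial value satisfies $\bar u\sim(1+s)^{-1}$. Moreover
\[
(u-\bar u)'=-2\varkappa(u+\bar u)(u-\bar u)+2n_1 ,
\]
so by continuity $|u-\bar u|\lesssim T^{-3}$ on $[0,T]$. Thus $\int_0^T|u|\,ds\lesssim\log T$. This gives (a) and (c) of Lemma \ref{lem:wkb} with $m=d-2$.

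In the coordinates $(t,n,u)$ the backward flow contracts $n$, and it expands $u$ by at most $\exp(C\int|u|)\le T^C$. So the fundamental matrix of the backward variational equation is bounded by a power of $T$ on every subinterval. Higher derivatives solve inhomogeneous versions of that equation, and (b) follows by induction.

\subsubsection{Inserting a focal point}
Let $z_*=(0,0,0,1)$, and fix a small $t_0>0$. We change the metric in a thin neighborhood of the segment
\[
\Sigma=\{y=0,\ u=1,\ -t_0\le t\le5t_0\}.
\]
Near the part $t\le2t_0$ we use the Heisenberg metric, for which $Y_0,Y_1,Y_j'$ are orthonormal. Apply Section \ref{sec:focus} to this metric at $z_*$, with $u-1$ in place of $u$ and $s_0=t_0/2$. The ray $\theta=0$ runs along $\Sigma$. On it, $\varphi_0=t$ and $V_0:=\nabla_H\varphi_0=Y_0$.

By Hamilton's equations, the rays from $z_*$ with $\eta=0$ satisfy
\[
y'=0,\qquad y_1=-\tfrac12\mu t^2+O(\mu^2),\qquad u=1-\tfrac16\mu t^3+O(\mu^2).
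\]
So for $t_0/2\le t\le5t_0$ and near $\Sigma$, the surface $\{\eta_c=0\}$ is a graph $\{y'=0,\ y_1=\Gamma_0(t,u)\}$ with $\Gamma_0(t,1)=0$. The field $V_0$ is tangent to it.

Let $\chi_1(t)$ equal $1$ for $t\le3t_0$ and $0$ for $t\ge4t_0$. Put
\[
\varphi=\chi_1\varphi_0+(1-\chi_1)t,\qquad S=\{y'=0,\ y_1=\chi_1\Gamma_0\}.
\]
The following horizontal fields are tangent to $S$ and equal $Y_0$ on $\Sigma$: the field $V_0$ for $t\le3t_0$, the field $V_1$ for $t\ge4t_0$, and the field $Y_0+Y_0(\chi_1\Gamma_0)\partial_{y_1}$ throughout. Patch them with a partition of unity in $t$, and divide by the derivative of $\varphi$ along the resulting field.

This yields a horizontal field $V$ near $\Sigma$ which is tangent to $S$ and satisfies $V\varphi=1$. It equals $V_0$ for $t\le2t_0$ and $V_1$ near $t=5t_0$. The inner products on $H$ with $\langle V,\cdot\rangle=d\varphi|_H$ form a nonempty convex set. We can therefore choose a metric near $\Sigma$ with $\nabla_H\varphi=V$ which joins the Heisenberg metric to the metric of the trapping region. Away from $\Sigma$ we keep the latter.

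The amplitudes in \eqref{eq:out} are supported within $O(\rho)$ of $S$. Hence, for small $\delta$, their orbits reach $t=5t_0$ with $|n|\lesssim\rho$ and $u$ close to $1$. By \eqref{eq:ode}, $u$ has dropped by a fixed amount when $t$ reaches $\frac34$, and up to time $T$ it stays away from $1$. So these orbits do not return to the modified region, and Lemma \ref{lem:wkb} applies with $m=d-2$. We obtain
\begin{equation}\label{eq:late}
\|e^{-i(s_0+T)P}P^jw(0)\|_\infty\lessapprox h^{\frac{d-1}2}\rho^{\frac{d-2}2}=\rho^{2d-\frac52}.
\end{equation}

\subsubsection{The size at the focal point}
For the Heisenberg metric, $\psi=t+\mu(u-1)+\widetilde\psi(t,y,\theta)$ with $\widetilde\psi|_{t=0}=y\cdot\eta$. Thus $|\nabla_y\widetilde\psi|\lesssim|\eta|+|t|$. The eikonal equation then gives $|\partial_t\widetilde\psi|\lesssim|y|+|\eta|^2+t^2$.

Since $\rho^3=h$, it follows that $|\psi-t|\le h/2$ for $|\eta|\le\rho$, $|\mu|\le\delta$, on the set
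\[
|t|\le c\rho,\qquad|y|\le c\rho^2,\qquad|u-1|\le c\rho^3 .
\]
This set has measure $\sim\rho^{2d}$, and on it $|w(0)|\gtrsim\rho^{d-2}$ by \eqref{eq:w}. Lemma \ref{lem:sub} and \eqref{eq:late} give
\[
\rho^{d-2+2d/q}\lessapprox h^{-\nu}\rho^{2d-5/2},
\]
that is, $\nu\ge\frac{2d}3\gamma-\frac16$. Together with the two preceding bounds, this proves Theorem \ref{thm:BR}(iii). \qed

\appendix
\section{The Hessian of the phase}\label{app}

We work in a chart, with $x=(t,y)$ and $\theta=(\eta,\mu)\in\R^{d_1-1}\times\R^{d_2}$. Let $\psi(z,\theta)$ be a smooth solution of
\[
|\nabla_H\psi|^2=E\sim1,\qquad\psi|_{t=s}=(y,u)\cdot\theta,
\]
such that $V=\nabla_H\psi$ satisfies $Vt\sim1$.

\begin{lemma}\label{lem:hess}
If $\ell=t-s\neq0$ is small, the quadratic form $\mathcal Q=-\ell^{-1}\partial_\theta^2\psi$ satisfies
\[
\mathcal Q(\dot\eta,0)\sim|\dot\eta|^2,\qquad\min_{\dot\eta}\mathcal Q(\dot\eta,\dot\mu)\sim\ell^2|\dot\mu|^2 .
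\]
\end{lemma}

\begin{proof}
Fix $\dot\theta=(\dot\eta,\dot\mu)$ and let $g=\dot\theta\cdot\partial_\theta\psi$. Differentiating the eikonal equation once and twice gives
\[
Vg=0,\qquad V\big((\dot\theta\cdot\partial_\theta)^2\psi\big)=-|\nabla_Hg|^2 .
\]
As $\partial_\theta^2\psi=0$ at $t=s$, the number $\mathcal Q(\dot\theta)$ is comparable to the average of $|\nabla_Hg|^2$ over the integral curve of $V$ from $\{t=s\}$ to $z$. Along this curve, with parameter $\sigma$, write
\[
(X_jg)_j=a+\sigma b+O(\sigma^2|\dot\theta|).
\]
At $\sigma=0$ we have $dg=\dot\tau\,dt+\dot\eta\,dy+\dot\mu\,du$ with $|\dot\tau|\lesssim|\dot\theta|$. Since $Vg=0$,
\[
b_j=[V,X_j]g=\sum_i(X_i\psi)\,\omega_{ij}(dg)+O(|a|).
\]
If $|a|\ll|\dot\theta|$, then \eqref{eq:fat} gives $|b|\gtrsim|\dot\theta|$. Thus $|a|+|b|\sim|\dot\theta|$ in all cases, and for small $\ell$
\[
\mathcal Q(\dot\theta)\sim|a|^2+\ell^2|\dot\theta|^2 .
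\]

The linear map $\dot\theta\mapsto a$ takes values in the hyperplane of $\R^{d_1}$ orthogonal to $(X_j\psi)_j$. For $\dot\mu=0$ we have $|a|\sim|\dot\eta|$, because $H$ projects isomorphically onto $\R^{d_1}$. This proves the first assertion. It also shows, by counting dimensions, that for each $\dot\mu$ there is an $\dot\eta=O(|\dot\mu|)$ with $a=0$. The second assertion follows.
\end{proof}

\end{document}
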